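\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[hmargin=3cm,vmargin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Y}{\mathcal{Y}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}

\title{Thomas' conjecture for free amalgamation classes, and $2^{\aleph_0}$ multiply transitive maximal-closed subgroups of $\Sym(\mathbb{N})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Thomas conjectured that a countable homogeneous structure in a finite relational language has only finitely many reducts. We prove the conjecture for all structures with free amalgamation, in every arity. Each reduct of such a structure is described by one retraction and finitely many switching operations. The number of reducts stays finite when a generic linear order and finitely many constants are added, and it is bounded in terms of the language alone.

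As an application, for every $t$ we construct $2^{\aleph_0}$ pairwise non-isomorphic $t$-transitive maximal-closed subgroups of $\Sym(\mathbb{N})$. These results extend work of Agarwal and Kompatscher on the Henson digraphs.
\end{abstract}

The reducts of an $\aleph_0$-categorical structure correspond to the closed permutation groups that contain its automorphism group. This article studies them for homogeneous structures with free amalgamation, and has consequences on both sides of the correspondence.

On the side of reducts, the guiding problem is Thomas' conjecture \cite{tho91}. It has been confirmed, by listing the reducts, for the random graph and the Henson graphs \cite{tho91}, the random hypergraphs \cite{tho96}, $(\mathbb{Q},<)$ with a constant \cite{jz08}, the random ordered graph \cite{bpp15}, the generic digraph \cite{aga16} and the Henson graphs with a constant \cite{pon17}. Agarwal and Kompatscher \cite{ak18} did the same for the uncountable family of Henson digraphs. Every one of these structures has free amalgamation, or comes from such a structure by adding an order or constants. We prove the conjecture for all structures of this kind, with no restriction on the finite language or on the forbidden configurations. The conjecture was previously known for some broad classes without the independence property \cite{sim22,bdr24,bdr25}. Closer to our setting is the finite length theorem of Yang, Boja\'nczyk and Klin \cite{ybk26}, a linear analogue of the conjecture, which covers ordered free amalgamation classes of arity at most two. The conjecture in general is not settled here.

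On the side of permutation groups, it was shown in \cite{ak18} that $\Sym(\mathbb{N})$ has $2^{\aleph_0}$ pairwise non-isomorphic maximal-closed subgroups. Those groups preserve a digraph and are not 2-transitive. We obtain $2^{\aleph_0}$ examples with any prescribed finite degree of transitivity.

We use the canonical functions of Bodirsky, Pinsker and Tsankov \cite{bp11,bpt13}, but do not enumerate their behaviours. We first pass to the image of a canonical function of minimal range, in the spirit of model-complete cores of Ramsey structures \cite{bod15}. On this image all locally defined operations turn out to be invertible. They form a compact group, which accounts for the order-preserving part of the reduct and has generators with boundedly many parameters. The generators are found by comparing embeddings that differ at one point, a device whose linear version is used in \cite{bfkm24,ybk26}. They generalise the hypergraph switchings of \cite{tho96}.

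Section 1 contains the preliminaries. The main theorem is stated in Section 2.1. Section 2.2 constructs the minimal image, Section 2.3 analyses the canonical functions on it, and Section 2.4 completes the proof. The maximal-closed subgroups are constructed in Section 3.

\section{Preliminaries}

\subsection{Notational Conventions}
Languages are finite and relational, without nullary symbols, and structures are countable. We write $A|_U$ for the substructure of $A$ induced on $U$. If $\alpha$ is an injection into a structure $B$, then $\alpha^*B$ is the structure on the domain of $\alpha$ that makes $\alpha$ an embedding. We say $A$ \emph{omits} $B$ if $B$ does not embed in $A$. An embedding \emph{over} $X$ fixes $X$ pointwise, and $\Aut(A,X)$ is the group of automorphisms over $X$. We write $U+x$ for $U\cup\{x\}$ and $U-X$ for set difference. Compactness arguments take place in products of finite sets, such as the space of all structures on a given set.

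A \emph{chain} is a linear order divided into a fixed finite number of convex, possibly empty parts. These are its \emph{sorts}, numbered from bottom to top. Embeddings of chains preserve the order and each sort. A chain is \emph{dense} if every sort is isomorphic to $(\mathbb{Q},<)$. Dense chains are homogeneous and embed all chains. We will often consider different chains on the same set.

\subsection{Free Amalgamation}
\begin{Def}
A countably infinite homogeneous structure $\M$ is \emph{free homogeneous} if its age is closed under free amalgams. That is, if $A_1,A_2$ are in the age and agree on their intersection, then so is their union, with no further tuples added to any relation. We write $(\M,<)$ for the Fra\"iss\'e limit of the class of all linear orderings of members of the age. It is an expansion of $\M$.
\end{Def}

The proof passes through classes that need not have free amalgamation. The next definition records what they retain. For a class $\CC$ of finite structures, a \emph{$\CC$-structure} is a structure whose age is contained in $\CC$. The \emph{colour} of a point is the isomorphism type of the substructure on that point.

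\begin{Def}
A class $\CC$ of finite ordered structures, closed under isomorphisms and substructures, is \emph{local} if the following hold.
\begin{enumerate}[(L1)]
\item Each colour is assigned a sort, and every sort is used, in such a way that each member of $\CC$ becomes a chain. We write $\CC(V)$ for the set of $\CC$-structures whose chain is $V$.
\item Whenever a finite chain $V$ is the union of subchains $V_1,V_2$, and $A_1\in\CC(V_1)$ and $A_2\in\CC(V_2)$ agree on $V_1\cap V_2$, a common extension $A_1*A_2=A_2*A_1\in\CC(V)$ is specified. This operation commutes with isomorphisms of the chain $V$, and for all $U\subseteq V$,
\[(A_1*A_2)|_U=A_1|_{U\cap V_1}*A_2|_{U\cap V_2}.\]
\item $\CC$ is \emph{Ramsey}: for all $A,B\in\CC$ there is $C\in\CC$ such that, for any partition of the copies of $A$ in $C$ into two parts, some copy of $B$ has all its copies of $A$ in one part.
\end{enumerate}
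\end{Def}

By (L2), a local class has strong amalgamation. We call copies of its Fra\"iss\'e limit \emph{generic}. Thus a $\CC$-structure $Z$ is generic if and only if, for all finite $U\subseteq Z$, every extension of $Z|_U$ in $\CC$ embeds in $Z$ over $U$. A generic structure has a dense chain, and stays generic when finitely many points are deleted. Also, every $\CC$-structure on a subchain of $V$ extends to a member of $\CC(V)$.

\begin{fact}[Ne\v{s}et\v{r}il--R\"odl \cite{nr83}]\label{nr}
If $\M$ is free homogeneous, then the age of $(\M,<)$ is Ramsey.
\end{fact}

This age is therefore a local class, with one sort and with the free amalgam as $*$.

\subsection{Reducts}
Let $\N$ be homogeneous, with age $\K$. A \emph{reduct} of $\N$ is a structure on the same domain whose relations are $\emptyset$-definable in $\N$. We identify interdefinable reducts. They then correspond bijectively to the closed groups $G$ with $\Aut(\N)\le G\le\Sym(N)$; see \cite{hod97}.

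Fix such a group $G$. For $A,B\in\K$ on the same set, write $A\approx_G B$ if there are embeddings $\alpha:A\to\N$, $\beta:B\to\N$ and $g\in G$ with $g\alpha=\beta$. By homogeneity the choice of embeddings does not matter. For infinite $\K$-structures, $A\approx_GB$ means that this holds on every finite subset. We drop the subscript when $G$ is clear.

The relation $\approx$ is a closed equivalence relation, and it is preserved by restriction and by relabelling the underlying set. It determines $G$, since a permutation $g$ lies in $G$ exactly when $g^*\N\approx\N$. It also has an extension property.
\begin{itemize}
\item[(E)] If $A\approx B$ and $A'$ is a $\K$-structure extending $A$, then there is $B'\approx A'$ extending $B$.
\end{itemize}
For finite $A$, embed $A'$ in $\N$ and apply an element of $G$ witnessing $A\approx B$. The general case follows by compactness.

\subsection{Canonical Functions}
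A topological group is \emph{extremely amenable} if each of its continuous actions on a non-empty compact Hausdorff space has a fixed point.

\begin{thm}[\cite{kpt05,bpt13}]\label{blackbox}
Let $Z$ be a homogeneous ordered structure. Its age is Ramsey if and only if $\Aut(Z)$ is extremely amenable. In that case $\Aut(Z,X)$ is extremely amenable for every finite $X\subseteq Z$.
\end{thm}

This applies to generic structures and, by the product Ramsey theorem, to dense chains.

A structure $Y$ on the domain of $Z$ is \emph{canonical over $X$} if it is invariant under $\Aut(Z,X)$. A self-injection $f$ of $Z$ is a canonical function with constants $X$ in the usual sense exactly when $f^*Z$ is canonical over $X$. We will work with the structure in place of the function. Three observations are used throughout.
\begin{itemize}
\item Only finitely many structures in a given language are canonical over a given finite $X$.
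\item By Theorem \ref{blackbox}, every non-empty closed $\Aut(Z,X)$-invariant set of structures contains one that is canonical over $X$.
\item If $Y$ is canonical over $X$, it has a \emph{behaviour} $F$. For $B$ in the age of $Z$ extending $Z|_X$, this is given by $F(B)=\beta^*Y$, where $\beta:B\to Z$ is any embedding over $X$. The map $F$ commutes with restriction to sets containing $X$.
\end{itemize}

\section{Classification of the Reducts}

\subsection{Statement of Main Result}
\begin{Def} Let $\K$ be a local class.
\begin{enumerate}[(i)]
\item A \emph{retraction} $e$ of $\K$ assigns to each $A\in\K$ a structure $e(A)\in\K$ on the same set. It must commute with isomorphisms and restrictions and satisfy $e\circ e=e$. It is \emph{monotone} if $e(A)$ always has the same chain as $A$.
\item A \emph{switching of degree $j$} assigns to each finite chain $V$ and each $j$-element set $S\subseteq V$ a permutation $\sigma_S$ of $\K(V)$. It must commute with isomorphisms and satisfy
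\[\sigma_S(A)|_U=\begin{cases}\sigma_S(A|_U)&\text{if }S\subseteq U,\\ A|_U&\text{otherwise.}\end{cases}\]
\end{enumerate}
\end{Def}

For digraphs, reversing all edges is a switching of degree 0, and reversing the edges at one vertex is a switching of degree 1, provided the class is closed under these operations. They are the maps $-$ and $sw$ of \cite{ak18}. Under the same proviso, directing every edge upwards is a monotone retraction, which remembers only the underlying graph.

\begin{thm}\label{main}
Let $\M$ be a free homogeneous structure in a finite relational language $L$ with arities at most $k$, where $k\ge2$. Let $\K$ be the age of $(\M,<)$.
\begin{enumerate}[(i)]
\item Let $G$ be a closed supergroup of $\Aut(\M)$. There are a monotone retraction $e$ of $\K$ and a set $\Sigma$ of switchings of $e(\K)$, of degrees less than $k$, with the following property. For $A,B\in\K$ on the same chain, $A\approx_GB$ if and only if finitely many applications of members of $\Sigma$ turn $e(A)$ into $e(B)$.
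\item For all $n\geq0$ and $\bar c\in M^n$, the structure $(\M,<,\bar c)$ has only finitely many reducts. Their number is bounded by a function of $L$ and $n$. In particular, $\M$ has only finitely many reducts.
\end{enumerate}
\end{thm}

In (i), the relation $\approx_G$ ignores the order, so $(e,\Sigma)$ determines $G$. Retractions and switchings are determined by their effect on structures with at most $k$ points. Hence (i) already gives Thomas' conjecture for $\M$. By (ii), every closed group $G$ with $\Aut(\M,<,\bar c)\le G<\Sym(M)$ lies in a maximal-closed subgroup.

For hypergraphs the description is explicit. Let $sw_j$ be the operation that exchanges edges and non-edges among the $k$-sets containing a chosen $j$-set. For the random hypergraph, the following is due to Thomas \cite{tho96}.

\begin{cor}\label{hyper}
Let $\M$ be a free homogeneous $k$-uniform hypergraph, and let $G\ne\Sym(M)$ be a closed supergroup of $\Aut(\M)$. Then in Theorem \ref{main}(i), $e$ is the identity and $\Sigma$ can be taken to be a subset of $\{sw_0,\dots,sw_{k-1}\}$. Hence $\M$ has at most $2^k+1$ reducts.
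\end{cor}

\subsection{Understanding the reducts}
In Sections 2.2 and 2.3, $\K$ is any local class with arities at most $k$, and $G$ is a closed supergroup of the automorphism group of its Fra\"iss\'e limit. We write $A\sim B$ if $A\approx B$ and the two structures have the same chain.

\begin{lem}\label{orders}
Let $Z$ be generic for a local class, and let $\prec$ be a linear order on $Z$ that is canonical over a finite set $X$. For $a<b$ outside $X$, whether $a\prec b$ depends only on the $\Aut(Z,X)$-orbits of $a$ and of $b$. In particular, on each orbit $\prec$ equals $<$ or $>$.
\end{lem}

\begin{proof}
Call a pair $a<b$ \emph{free} if $Z|_{X+a+b}=Z|_{X+a}*Z|_{X+b}$. The statement holds for free pairs, because the orbit of a free pair is determined by the orbits of its entries.

Let $a<b$ lie in one orbit. There is $c$ in that orbit with $a<c<b$ and $Z|_{X+a+b+c}=Z|_{X+a+b}*Z|_{X+c}$. Both $(a,c)$ and $(c,b)$ are free, so by transitivity $\prec$ orders $(a,b)$ as it orders a free pair. Thus $\prec$ is monotone on each orbit.

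Now let $a<b$ be arbitrary. By (L2) there are $a^-,a^+$ in the orbit of $a$ with $a^-<a<a^+<b$, each forming a free pair with $b$. They lie on the same $\prec$-side of $b$, and $a$ lies $\prec$-between them. So $(a,b)$ is again ordered as a free pair.
\end{proof}

\begin{lem}\label{image}
The image $\CC$ of a retraction $e$ of $\K$ is a local class for a suitable choice of sorts. If $e$ is monotone, the sorts are those of $\K$.
\end{lem}

\begin{proof}
The members of $\CC$ are the fixed points of $e$, so $\CC$ is closed under substructures. A copy of a member of $\CC$ in a structure $C\in\K$ is unchanged in $e(C)$. So if $C$ witnesses (L3) in $\K$ for $A,B\in\CC$, then $e(C)$ witnesses it in $\CC$. If $e$ is monotone, the operation $e(A_1*A_2)$ gives (L2) and we are done.

In general, for colours $p,q$ of $\CC$, write $p\preceq q$ if some member of $\CC$ has a point of colour $p$ below a point of colour $q$. In that case $e$ preserves the order of one pair $a<b$ with colours $p,q$. By Lemma \ref{orders} with $X=\emptyset$, it preserves the order of all such pairs. Applying $e$ to structures with two and three points now shows that $\preceq$ is total and transitive. Take the equivalence classes of this preorder as the new sorts. Then (L1) holds.

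The new sorts refine the old ones and are ordered compatibly with them. So for $A_1,A_2$ as in (L2) on a new chain $V$, we can form $A_1*A_2$ in $\K$. Every pair $a<b$ in it has colours $p\preceq q$. Hence $e$ changes neither the colours nor the order, and $e(A_1*A_2)\in\CC(V)$. This operation gives (L2).
\end{proof}

Call a class $\CC\subseteq\K$ \emph{$\approx$-minimal} if there is no $B\in\CC$ such that every member of $\CC$ is $\approx$-equivalent to a member of $\CC$ omitting $B$. Define \emph{$\sim$-minimal} likewise; this is a weaker condition.

\begin{lem}\label{retraction}
There is a retraction $e$ of $\K$ with $\approx$-minimal image such that $e(A)\approx A$ for all $A$. There is also a monotone retraction $e$ with $\sim$-minimal image such that $e(A)\sim A$ for all $A$.
\end{lem}

\begin{proof}
Let $Z$ be generic for $\K$. Among the finitely many $Y\approx Z$ that are canonical over $\emptyset$, choose one whose age $\CC$ is minimal under inclusion. Its behaviour $F$ has image $\CC$. Each positive power of $F$ is the behaviour of another such structure and has image contained in $\CC$, hence equal to $\CC$. There are finitely many powers, so one of them is idempotent. Call it $e$.

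Suppose $B$ witnesses that $\CC$ is not $\approx$-minimal. Applying $e$ first, we see that every finite substructure of $Z$ is equivalent to a member of $\CC$ omitting $B$. By compactness there are $\CC$-structures $Y\approx Z$ omitting $B$. They form a closed invariant set, so one of them is canonical over $\emptyset$. This contradicts the choice of $\CC$.

For the second statement, use $\sim$ in place of $\approx$ throughout.
\end{proof}

From now on $e$ is one of these retractions and $\CC$ is its image. Sorts, $\sim$, $*$ and the word `generic' refer to $\CC$. Property (E) holds within the $\CC$-structures, since we may apply $e$ to $B'$.

\subsection{Analysis of Canonical Functions}
We first show that $\sim$ is the orbit relation of a compact group with generators of bounded complexity. We then show that every change of the chain can be undone by canonical functions with one constant in each sort. Only the first step is needed for Theorem \ref{main}(i).

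\subsubsection{Functions that preserve the chain}
Here we assume that $\CC$ is $\sim$-minimal.

\begin{Def}
A \emph{local map} on a chain $Q$ is a family $\gamma$ of maps $\gamma_U:\CC(U)\to\CC(U)$, for finite $U\subseteq Q$, that commute with restrictions and satisfy $\gamma_U(A)\sim A$. For finite $S\subseteq Q$, let $\Gamma_S(Q)$ be the set of local maps such that $\gamma_U$ is the identity whenever $S\not\subseteq U$. We write $\Gamma(Q)$ for $\Gamma_\emptyset(Q)$, the set of all local maps.
\end{Def}

Each $\Gamma_S(Q)$ is a compact monoid acting continuously on $\CC(Q)$, and $\Gamma_T(Q)\subseteq\Gamma_S(Q)$ when $S\subseteq T$. A local map is determined by the $\gamma_U$ with $|U|\le k$. It can be pulled back along an embedding of chains $\alpha:V\to Q$, giving a local map $\gamma^\alpha$ on $V$.

\begin{lem}\label{group}
Let $Q$ be dense and $\gamma\in\Gamma_S(Q)$.
\begin{enumerate}[(i)]
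\item Every $\gamma_U$ is a bijection. Hence $\Gamma_S(Q)$ is a compact group.
\item $\gamma_S$ is the identity. Hence $\Gamma_S(Q)$ is trivial if $|S|\ge k$.
\item If $Q$ is a subchain of a chain $Q'$, then $\gamma$ extends to an element of $\Gamma_S(Q')$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Suppose $\gamma_U$ is not a bijection, and let $V$ be a finite chain. For each subchain $U'\cong U$ of $V$, pull $\gamma$ back along an embedding $V\to Q$ that sends $U'$ to $U$. Let $\delta$ be the composite of all these local maps, in any order. Each $\delta_{U'}$ is a composite of self-maps of a finite set, one of which is not a bijection. So it misses some member of $\CC(U')$. Label $U'$ by the isomorphism type of such a member.

Given $m$, take $V$ large enough. By the product Ramsey theorem it has a subchain with $m$ points in each sort on which the label is constant. Some label $B$ occurs in this way for infinitely many $m$. Any $A\in\CC$ can be placed on one of the corresponding subchains, and then $\delta(A)\sim A$ omits $B$. This contradicts minimality. The inverses $\gamma_U^{-1}$ clearly form an element of $\Gamma_S(Q)$.

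(ii) Suppose $\gamma_S(A)\ne A$. Put $\delta_U(B)=\gamma_U(B)$ if $S\subseteq U$ and $B|_S=A$, and $\delta_U(B)=B$ otherwise. Since $\gamma$ acts trivially on sets not containing $S$, this is a local map. But $\delta_S$ misses $A$, contradicting (i).

(iii) For each finite $V\subseteq Q'$ containing $S$, pull $\gamma$ back along an embedding $V\to Q$ that fixes $V\cap Q$. Then use compactness.
\end{proof}

Call $\gamma\in\Gamma_S(Q)$ \emph{elementary at $S$} if $\gamma^\alpha=\gamma$ for all $\alpha\in\Aut(Q,S)$. When there is one sort, such a map defines a switching of degree $|S|$.

\begin{lem}\label{generation}
Let $Q$ be dense. Then $\Gamma_S(Q)$ is topologically generated by the maps that are elementary at sets $T\supseteq S$ with $|T|<k$.
\end{lem}

\begin{proof}
We use downward induction on $|S|$, starting from Lemma \ref{group}(ii). Let $\gamma\in\Gamma_S(Q)$ and let $V\supseteq S$ be finite. By Theorem \ref{blackbox}, the closure of $\{\gamma^\alpha:\alpha\in\Aut(Q,S)\}$ contains a map $\sigma$ that is elementary at $S$. So $\gamma^\alpha$ agrees with $\sigma$ on $V$ for some embedding $\alpha:V\to Q$ over $S$.

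The inclusion $V\to Q$ is linked to $\alpha$ by a finite sequence of embeddings over $S$ in which consecutive terms differ at one point. Indeed, from either embedding we reach their pointwise maximum by raising the values one at a time, from the top down.

Let $\beta,\beta'$ be consecutive terms, differing at $v\notin S$. Extend them to embeddings $Q\to Q$ that differ only at $v$. This is done by mapping the points below $v$ below both $\beta(v)$ and $\beta'(v)$, and the points above $v$ above both. Then
\[\gamma^\beta(\gamma^{\beta'})^{-1}\in\Gamma_{S+v}(Q).\]
Multiplying along the sequence, we see that $\gamma$ agrees on $V$ with a product of $\sigma$ and elements of groups $\Gamma_{S+v}(Q)$. The inductive hypothesis applies to these groups.
\end{proof}

A canonical function with constants will give us local maps that are only partially defined. The next lemma completes them.

\begin{lem}\label{partial}
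Let $Q$ be dense, let $S\subseteq W\subseteq Q$ be finite, and let $A\in\CC(W)$. Suppose $\phi_U(B)\in\CC(U)$ is defined for all finite $U\subseteq Q$ and all $B\in\CC(U)$ that agree with $A$ on $U\cap W$. Suppose that $\phi$ commutes with restrictions, that $\phi_U(B)\sim B$, and that $\phi_U(B)=B$ when $S\not\subseteq U$. Then $\phi$ extends to an element of $\Gamma_S(Q)$.
\end{lem}

\begin{proof}
Call $T\subseteq W$ \emph{good} if $\phi_U$ is the identity on its domain whenever $U\cap W\subseteq T$. We use induction on the number of subsets of $W$ that are not good. If there are none, the identity extends $\phi$.

Otherwise let $T$ be a minimal set that is not good. Then $S\subseteq T$. On the dense chain $Q-(W-T)$, define
\[\psi_U(B)=\begin{cases}\phi_U(B)&\text{if }T\subseteq U\text{ and }B|_T=A|_T,\\ B&\text{otherwise.}\end{cases}\]
All proper subsets of $T$ are good, so $\psi$ commutes with restrictions. By Lemma \ref{group} it extends to an invertible element of $\Gamma_T(Q)$, which we also call $\psi$.

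The family $\psi^{-1}\phi$ satisfies the hypotheses of the lemma, and $T$ is good for it. A set that was good for $\phi$ does not contain $T$, and so remains good. By induction $\psi^{-1}\phi$ extends to some $\gamma\in\Gamma_S(Q)$. Then $\psi\gamma$ extends $\phi$.
\end{proof}

We come to the central lemma. We need it for $S=\emptyset$; the general form carries the induction.

\begin{lem}\label{central}
Let $Z\in\CC(Q)$ be generic and let $S\subseteq Q$ be finite. Let $Y\in\CC(Q)$ satisfy $Y\sim Z$ and agree with $Z$ on every set not containing $S$. Then $Y=\gamma(Z)$ for some $\gamma\in\Gamma_S(Q)$.
\end{lem}

\begin{proof}
If $|S|>k$ then $Y=Z$. We continue by downward induction on $|S|$, for all $Q$, $Z$ and $Y$ at once.

As $\Gamma_S(Q)$ is compact, it suffices to fix a finite $X\supseteq S$ and find $\gamma$ with $\gamma(Z)|_X=Y|_X$. The structures that satisfy the hypotheses on $Y$ and agree with $Y$ on $X$ form a closed $\Aut(Z,X)$-invariant set. So we may assume that $Y$ is canonical over $X$, with behaviour $F$. Write $X-S=\{x_1,\dots,x_m\}$, and put
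\[R_0=Q-(X-S),\qquad R_i=R_{i-1}+x_i.\]
We show that for each $i$ there is $\gamma_i\in\Gamma_S(Q)$ such that $\gamma_i(Z)$ agrees with $Y$ on $R_i$. Since $R_m=Q$, this proves the lemma.

\textbf{The case $i=0$.} Fix a finite $W$ with $S\subseteq W\subseteq R_0$. Let $U\subseteq R_0$ be finite, and let $B\in\CC(U)$ agree with $Z$ on $U\cap W$. If $S\not\subseteq U$, put $\phi_U(B)=B$. If $S\subseteq U$, put
\[B^+=B*Z|_{(U\cap W)\cup X},\qquad\phi_U(B)=F(B^+)|_U.\]
The amalgam is taken on the subchain $U\cup X$ of $Q$. Its two factors meet in $U\cap W$, so it is defined, and it extends $Z|_X$. Since $Y\sim Z$, we have $\phi_U(B)\sim B$.

We check that $\phi$ commutes with restriction from $U\supseteq S$ to a subset $U'$. If $S\subseteq U'$, then (L2) gives $B^+|_{U'\cup X}=(B|_{U'})^+$, which is what is needed. If $S\not\subseteq U'$, then an embedding $B^+\to Z$ over $X$ maps $U'$ to a set not containing $S$. There $Y$ and $Z$ agree, so $F(B^+)|_{U'}=B|_{U'}$.

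By Lemma \ref{partial}, $\phi$ extends to an element of $\Gamma_S(R_0)$. Moreover,
\[\phi_W(Z|_W)=F(Z|_{W\cup X})|_W=Y|_W.\]
As $W$ was arbitrary, compactness gives an element of $\Gamma_S(R_0)$ taking $Z|_{R_0}$ to $Y|_{R_0}$. Let $\gamma_0\in\Gamma_S(Q)$ extend it.

\textbf{From $i-1$ to $i$.} The structure $\gamma_{i-1}^{-1}(Y)$ agrees with $Z$ on $R_{i-1}$ and on every set not containing $S$. So the two agree on every subset of $R_i$ not containing $S+x_i$. As $Z|_{R_i}$ is generic, the inductive hypothesis gives $\delta\in\Gamma_{S+x_i}(R_i)$ taking $Z|_{R_i}$ to $\gamma_{i-1}^{-1}(Y)|_{R_i}$. Extend $\delta$ to an element of $\Gamma_{S+x_i}(Q)$, and put $\gamma_i=\gamma_{i-1}\delta$.
\end{proof}

\subsubsection{Functions that change the chain}
Here we assume that $\CC$ is $\approx$-minimal.

\textbf{Notation and facts.} For chains $V,V'$ on the same set, write $V\Rightarrow V'$ if every member of $\CC(V)$ is $\approx$-equivalent to a member of $\CC(V')$. This relation is transitive, and it holds if and only if it holds on all finite subsets. A sort is \emph{loose} if $V\Rightarrow V'$ whenever $V'$ arises from $V$ by reordering that sort. A loose sort has only one colour. Otherwise we could move all points of one colour to the top of the sort and so omit a two-point member of $\CC$.

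\begin{lem}\label{onepoint}
Let $Z\in\CC(Q)$ be generic and let $Y\in\CC(Q')$ satisfy $Y\approx Z$. Suppose the chains $Q,Q'$ agree outside one point $x$. Then $x$ has the same sort in both, and either $Q=Q'$ or this sort is loose.
\end{lem}

\begin{proof}
By Lemma \ref{central}, some local map on $Q-x$ takes $Y|_{Q-x}$ to $Z|_{Q-x}$. Extend it to $Q'$ and apply it to $Y$. Thus we may assume that $Y$ and $Z$ agree outside $x$.

Let $p$ be the colour of $x$ in $Z$. Given $A\in\CC$ and $v\in A$ of colour $p$, choose an embedding $\beta:A\to Z$ with $\beta(v)=x$. Then $\beta^*Y\approx A$, and the two agree outside $v$. If $x$ had a colour other than $p$ in $Y$, repeating this step would remove the colour $p$ from any $A$, contrary to minimality. So $x$ keeps its colour, and hence its sort.

Suppose $Q\ne Q'$. Then $x$ has moved past some $z$ in its sort, say upwards; the other direction is symmetric. By (L2) we can choose $\beta$ so that all points of $A$ in this sort land below $z$. Passing to $\beta^*Y$ then moves $v$ to the top of its sort and changes no colours. By repetition we can bring all points of colour $p$ to the top of the sort, in any prescribed order. By minimality $p$ is the only colour in the sort. So the sort is loose.
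\end{proof}

\begin{Def}
An \emph{exchange} is a pair $(P,P')$ of dense chains on one set, with a partition of that set into finitely many \emph{cells}, such that:
\begin{enumerate}[(i)]
\item the sorts of $P'$ are those of $P$, possibly renumbered;
\item in both chains, each cell is a convex subset of a sort and is isomorphic to $(\mathbb{Q},<)$;
\item on each cell, the two orders are equal or opposite.
\end{enumerate}
It is \emph{admissible} if $P\Rightarrow P'$. An \emph{instance} of it is a pair of finite chains $(\alpha^*P,\alpha^*P')$, where $\alpha$ is an injection.
\end{Def}

If $(P,P')$ is admissible, then so is $(P',P)$. To see this, restrict to a finite set with equally many points in each sort. The two chains are then $V$ and $\pi^*V$ for a permutation $\pi$, and the sequence $V\Rightarrow\pi^*V\Rightarrow(\pi^2)^*V\Rightarrow\cdots$ returns to $V$.

\begin{lem}\label{freepart}
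Let $Z\in\CC(Q)$ be generic, and let $Y\in\CC(Q')$ be canonical over a finite set $X$, with $Y\approx Z$. Put
\[D=\{a\in Z-X: Z|_{X+a}=Z|_X*Z|_{\{a\}}\}.\]
\begin{enumerate}[(i)]
\item The points of $D$ of any given colour are dense in their sort of $Q$. For every $y\notin X$, the structure $Z|_{D+y}$ is generic.
\item $(Q|_D,Q'|_D)$ is an admissible exchange.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $U\subseteq Z-X$ be finite and let $B\in\CC$ extend $Z|_U$ by new points. Amalgamate the chains $B$ and $U\cup X$ in any way, and embed $B*Z|_{U\cup X}$ in $Z$ over $U\cup X$. By (L2), all the new points land in $D$. Both assertions follow.

(ii) The set $X$ cuts the sorts of $Q$ into open intervals. The cells will be the intersections of these intervals with $D$. In each cell, the points of one colour form an orbit of $\Aut(Z,X)$.

Choose one interval in each sort, and let $J$ be their union. Let $F$ be the behaviour of $Y$. For $A\in\CC$, place $A$ on a subchain of $J$ and put $F_J(A)=F(A*Z|_X)|_A$. The map $F_J$ commutes with isomorphisms and restrictions, and $F_J(A)\approx A$. By minimality it is onto $\CC$. In particular it permutes the colours.

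Suppose $F_J$ sends distinct colours $p,q$ into one sort. By Lemma \ref{orders}, the $Q'$-order of a pair in $D\cap J$ with colours $p,q$ is a function of its $Q$-order. The two image colours occur in $\CC$ in both orders, so this function takes both values. Hence $p$ and $q$ belong to one sort, and $Q'$ either preserves the order of all these pairs or reverses the order of all of them. By density, it does the same on the points of colour $p$ in $D\cap J$, and on those of colour $q$.

We have shown that the inverse of our permutation of the colours preserves the relation of lying in one sort. As there are finitely many colours, so does the permutation itself. Thus $F_J$ permutes the sorts, and the previous paragraph applies to any two colours of one sort. Together with Lemma \ref{orders}, this shows that each chosen cell lies in one sort of $Q'$ and is ordered monotonically there. Changing the chosen interval in one sort does not affect the images of the other sorts. So the permutation of the sorts is independent of $J$.

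Now let $a,b$ lie in two distinct cells. By Lemma \ref{orders}, their $Q'$-order depends only on their cells and colours. But $a$ lies $Q'$-between two points of its cell of any prescribed colour of that sort, and likewise for $b$. So the order depends only on the cells. Hence the cells are convex in $Q'|_D$, and we have an exchange.

Finally, let $A\in\CC$ lie on a subchain of $Q|_D$, and let $\beta$ embed $A*Z|_X$ in $Z$ over $X$. Then $\beta$ preserves the $Q$-order of $A$ and keeps each point in its cell. So it preserves the chain $Q'|_A$ too. Thus $(\beta^*Y)|_A$ is equivalent to $A$ and has chain $Q'|_A$. This proves admissibility.
\end{proof}

Fix a generic $Z_0\in\CC(Q_0)$ and a set $X_0\subseteq Z_0$ with one point in each sort, both depending only on $\CC$. Let $\Y$ be the finite set of $\CC$-structures $Y\approx Z_0$ that are canonical over $X_0$. A \emph{basic move} replaces $B\in\CC$ by $\beta^*Y$, where $Y\in\Y$ and $\beta:B\to Z_0$ is an embedding. It preserves the $\approx$-class of $B$.

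\begin{lem}\label{moves}
If $A,B\in\CC$ and $A\approx B$, then finitely many basic moves turn $B$ into a structure with the same chain as $A$.
\end{lem}

\begin{proof}
Let $X$ be the common domain, and let $V_A,V_B$ be the two chains.

\textbf{Claim 1.} Some admissible exchange $(P,P')$ has an instance $(V_B,V)$ in which $V$ differs from $V_A$ only by reordering loose sorts.

Extend $A$ to a generic $Z$, with chain $Q$. By (E) there is a $\CC$-structure $Y\approx Z$ extending $B$, and we may take it canonical over $X$. Let $Q'$ be its chain, let $D$ be as in Lemma \ref{freepart}, and put $(P,P')=(Q'|_D,Q|_D)$. This exchange is admissible.

Each finite subchain $U$ of $Q'$ embeds in the dense chain $P$ over $U\cap D$. Pull back $P'$ along these embeddings and use compactness. We get a chain $Q_1$ that agrees with $Q$ on $D$, such that every finite part of $(Q',Q_1)$ is an instance of $(P,P')$. Then $Q'\Rightarrow Q_1$, so $Q_1$ carries a $\CC$-structure equivalent to $Z$.

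For $y\notin X\cup D$, apply Lemma \ref{onepoint} on $D+y$. It shows that $y$ has the same sort in $Q$ and $Q_1$, and that it defines the same cut in $D$ unless this sort is loose. As $D$ is dense in $Q$, the chains $Q$ and $Q_1$ agree outside $X$ up to reordering loose sorts. Reorder the loose sorts of $Q_1$ to obtain a chain $Q_2$ that agrees with $Q$ outside $X$. It still carries a $\CC$-structure equivalent to $Z$.

Repeat the argument with $Q-X$ in place of $D$ and with $y\in X$. It shows that $Q_2$, and hence $Q_1$, differs from $Q$ only by reordering loose sorts. Take $V=Q_1|_X$.

\textbf{Claim 2.} The exchange in Claim 1 can be chosen with exactly two cells in each sort.

Cells can be split, so it is enough to get at most two. Reorder each loose sort of $P'$ to match the order of $P$, and make it a single cell. This preserves the conclusion of Claim 1.

Consider a sort of $P'$ that is not loose. Let $I,J$ be cells in it that are adjacent in $P$, with $I<J$. Insert a new point $v$ into $P$ between them. Extend $P'$ to $v$ in two ways. In $P'_I$, put $v$ next to $I$, at the end that is its upper end in $P$. In $P'_J$, put $v$ next to $J$, at the end that is its lower end in $P$. All finite parts of $(P+v,P'_I)$ and of $(P+v,P'_J)$ are instances of $(P,P')$. Hence $P'_I\Rightarrow P'_J$ and $P'_J\Rightarrow P'_I$.

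Suppose that in one of these two chains $v$ is not an endpoint of its sort. That chain is dense, so it carries a generic structure, and Lemma \ref{onepoint} gives $P'_I=P'_J$. Then $I\cup J$ is convex and monotonically ordered in $P'$, and we merge the two cells.

When no merger remains, the upper end of $I$ and the lower end of $J$ must occupy the two ends of the sort in $P'$, for every adjacent pair $I<J$. This can hold for at most one pair. So at most two cells remain.

\textbf{Conclusion.} Identify $P$ with $Q_0-X_0$, so that the cells are the intervals cut out by $X_0$. By admissibility and (E), there are $\CC$-structures $Y\approx Z_0$ whose chain restricts to $P'$. They form a closed $\Aut(Z_0,X_0)$-invariant set, so one of them lies in $\Y$. Place $B$ on $P$ according to the instance $(V_B,V)$, and embed $B*Z_0|_{X_0}$ in $Z_0$ over $X_0$. The resulting basic move changes the chain of $B$ to $V$.

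Next let $x\in X_0$ lie in a loose sort. By the same argument, some member of $\Y$ has the chain obtained from $Q_0$ by moving $x$ to the top of its sort. The sort has one colour, so any of its points in a finite structure can be sent to $x$ by an embedding. Thus basic moves can reorder loose sorts arbitrarily, and they take us from $V$ to $V_A$.
\end{proof}

\subsection{Proof of main result}
\begin{proof}[Proof of Theorem \ref{main}]
(i) Let $e$ be the monotone retraction from Lemma \ref{retraction}, with image $\CC$. There is one sort. Let $\Sigma$ consist of the switchings given by local maps that are elementary at sets of size less than $k$. This set is closed under inverses. Both $e$ and the members of $\Sigma$ preserve $\approx$-classes, which gives one implication.

Conversely, let $A\approx B$ have the same chain. Extend $e(A)$ to a generic $Z\in\CC(Q)$. By (E) there is a $\K$-structure $Y\approx Z$ extending $e(B)$. Since $G\geq\Aut(\M)$, we may replace the order of $Y$ by that of $Q$ without changing its $\approx$-class. After applying $e$, we have $Y\in\CC(Q)$ and $Y\sim Z$, and $Y$ still extends $e(B)$. By Lemma \ref{central}, $Y=\gamma(Z)$ for some $\gamma\in\Gamma(Q)$. By Lemma \ref{generation}, $\gamma$ agrees on the domain of $A$ with a finite product of elementary maps. Each factor acts there trivially or as a member of $\Sigma$.

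(ii) We first prove the following.

\textbf{Claim.} The Fra\"iss\'e limit of any local class has finitely many reducts, and their number is bounded in terms of its language.

To a closed supergroup $G$ attach the triple $(e,\Gamma(Q_0),\Y)$, where $e$ is a retraction with $\approx_G$-minimal image $\CC$ as in Lemma \ref{retraction}. The number of possibilities for $e$ and $\Y$ is bounded in terms of the language. By Lemma \ref{generation}, $\Gamma(Q_0)$ is determined by its elementary maps at one set $S$ from each $\Aut(Q_0)$-orbit of sets of size less than $k$. Such a map is determined by one $\gamma_U$ for each $\Aut(Q_0,S)$-orbit of sets $U$ of size at most $k$. So the number of triples is bounded.

Suppose $G$ and $H$ have the same triple, and $A\approx_HB$. We show that $A\approx_GB$; by symmetry this gives $G=H$. Since $e$ preserves the classes of both relations, we may assume $A,B\in\CC$. Extend $A$ to a generic $Z\in\CC(Q)$, and extend $B$ to a $\CC$-structure $Y\approx_HZ$.

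By Lemma \ref{moves} for $H$, basic moves turn each finite $Y|_U$ into a member of $\CC(Q|_U)$. The two groups have the same basic moves. So by compactness there is $Y'\in\CC(Q)$ with $Y'\approx_GY$ and $Y'\approx_HY$. By Lemma \ref{central} for $H$, we have $Y'=\gamma(Z)$ for a local map $\gamma$. As $Q\cong Q_0$, this is also a local map for $G$. Hence $Y\approx_GY'\approx_GZ$, and so $A\approx_GB$. This proves the Claim.

Now let $\N=(\M,<,\bar c)$, with the constants regarded as singleton predicates. Consider the structure on $M-\bar c$ whose relations are those of $(\M,<)$, together with those obtained by substituting constants for some, but not all, of the variables. It is homogeneous, and its automorphism group is the restriction of $\Aut(\N)$. Its age is a local class. The sorts are the intervals cut out by $\bar c$, the operation $*$ is free amalgamation with $\bar c$ added to both factors, and (L3) follows from Fact \ref{nr} and Theorem \ref{blackbox}. By the Claim, as $G$ ranges over the closed supergroups of $\Aut(\N)$, there are boundedly many possibilities for the pointwise stabiliser $G_{\bar c}$.

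Let $\bar a_1,\dots,\bar a_m$ represent the orbits of $\Aut(\N)$ on $M^n$. For each $\bar a_i$ in the $G$-orbit of $\bar c$, there is a structure $Y_i\approx_G\N$ in which $\bar a_i$ interprets the constants. Choose it canonical over $\bar a_i$. There are boundedly many possibilities for the family $(Y_i)$, including its index set. It remains to show that this family and $G_{\bar c}$ determine $G$.

Let $H$ have the same family and stabiliser, and let $h\in H$. After composing $h$ with an automorphism of $\N$, we may assume $h(\bar a_i)=\bar c$ for some $i$. Then $h^*\N\approx_HY_i$, and $\bar a_i$ interprets the constants in both structures. On any finite set containing $\bar a_i$, the equivalence is therefore witnessed by an element of $H_{\bar c}=G_{\bar c}$. So $h^*\N\approx_GY_i\approx_G\N$, and $h\in G$. By symmetry $G=H$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hyper}]
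Since $G\ne\Sym(M)$, the hypergraph has both edges and non-edges. If $e$ identified them, then $e(A)$ would depend only on the chain of $A$, and $G$ would be $\Sym(M)$. As $e$ is idempotent, it is the identity. On each $k$-set, a local map either acts trivially or exchanges edge and non-edge. Since $\K$ and $\approx$ ignore the order, local maps can be pulled back along arbitrary injections.

In the proof of Lemma \ref{generation}, replace $\sigma$ by its pullback along an injection $Q\to Q$ that fixes $S$ and sends all other points above $S$. This pullback treats all $k$-sets containing $S$ alike. So it is either trivial or $sw_{|S|}$ applied at $S$. It agrees on $V$ with $\gamma^\alpha$ for some injection $\alpha$ over $S$. Any two injections $V\to Q$ over $S$ are linked by one-point changes, and each change extends to two injections $Q\to Q$ differing at that point only. The rest of the proof is unchanged. It shows that $\Gamma(Q)$ is topologically generated by the maps $sw_j$, $j<k$, that it contains.
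\end{proof}

\section{$2^{\aleph_0}$ multiply transitive maximal-closed subgroups of $\Sym(\mathbb{N})$}

A proper closed subgroup of $\Sym(\mathbb{N})$ is \emph{maximal-closed} if it lies in no other proper closed subgroup. For hypergraphs, the main theorem lets us force maximality by a condition on $k+1$ points. Call a $k$-uniform hypergraph \emph{sparse} if no $k+1$ vertices contain three edges.

\begin{lem}\label{maximal}
If $\M$ is a sparse free homogeneous $k$-uniform hypergraph with at least one edge, then $\Aut(\M)$ is maximal-closed.
\end{lem}

\begin{proof}
Let $G\ne\Sym(M)$ be a closed supergroup, and take $e$ and $\Sigma$ from Corollary \ref{hyper}. Suppose $\Sigma$ is non-empty. Then on some $k+1$ vertices, the age is closed under exchanging edges and non-edges in a fixed non-empty family $\mathcal{F}$ of $k$-sets. By free amalgamation, the age contains every hypergraph on these vertices with at most two edges. Choose one with $\max(0,3-|\mathcal{F}|)$ edges, none in $\mathcal{F}$. After switching it has at least three edges, a contradiction. So $\Sigma$ is empty and $G=\Aut(\M)$.
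\end{proof}

As in \cite{ak18}, we get many examples from an infinite anti-chain. For odd $n=2m+1\geq7$, define a 3-uniform hypergraph $T_n$ on $\mathbb{Z}_n\cup\{\infty\}$, viewing $\mathbb{Z}_n$ as a regular polygon. Its edges are the triangles of the polygon that contain the centre, and the triples $\{\infty,x,x+1\}$. The \emph{link} of a vertex is the graph of pairs that form an edge with it.

The link of $\infty$ is an $n$-cycle. The link of $0$ consists of the pairs $\{\infty,1\}$ and $\{\infty,-1\}$, and the pairs $\{i,-j\}$ with $1\le i,j\le m$ and $i+j>m$. The other links are rotations of this one. We note three consequences.
\begin{itemize}
\item No link has an isolated vertex, so any two vertices lie in a common edge.
\item No link contains a triangle, so $T_n$ is sparse.
\item With $\infty$ removed, the link of $0$ is bipartite with nested neighbourhoods, so it has no induced pair of disjoint edges. Hence the link of $0$ has no induced cycle of length at least 7.
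\end{itemize}
Embeddings preserve induced cycles in links. So $T_n$ embeds in $T_{n'}$ only if $n=n'$.

For $k\geq3$, form $T_n^k$ by taking $k-3$ new vertices and adding them to every edge of $T_n$. This hypergraph is sparse, and any two of its vertices lie in a common edge. The new vertices are exactly those that lie in all edges. The image of an embedding $T_n^k\to T_{n'}^k$ contains an edge, and hence all the new vertices, and their preimages must be new. The embedding therefore restricts to one of $T_n$ in $T_{n'}$. So the $T_n^k$ also form an anti-chain.

For a set $I$ of odd integers that are at least 7, consider the finite sparse $k$-uniform hypergraphs omitting $T_n^k$ for all $n\in I$. In each forbidden hypergraph, including those with $k+1$ vertices and at least three edges, any two vertices lie in a common edge. So the class has free amalgamation. Let $\M_I$ be its Fra\"iss\'e limit, with domain $\mathbb{N}$.

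\begin{thm}
For every $k\geq3$, the groups $\Aut(\M_I)$ are $2^{\aleph_0}$ maximal-closed subgroups of $\Sym(\mathbb{N})$. They are $(k-1)$-transitive and pairwise non-isomorphic as abstract groups.
\end{thm}

\begin{proof}
Maximality follows from Lemma \ref{maximal}, and $(k-1)$-transitivity from homogeneity.

A permutation conjugating $\Aut(\M_I)$ to $\Aut(\M_J)$ matches up their orbits on $k$-sets. It cannot exchange edges with non-edges, because $\M_I$ has $k+1$ vertices without an edge and $\M_J$ is sparse. So it is an isomorphism $\M_I\to\M_J$. Since $T_n^k$ embeds in $\M_I$ exactly when $n\notin I$, this forces $I=J$.

Finally, we use two results of Paolini and Shelah. Free homogeneous hypergraphs have the strong small index property \cite{ps1}. For $\aleph_0$-categorical structures with this property and no algebraicity, every abstract isomorphism of automorphism groups is induced by a bijection of the domains \cite{ps2}. The $\M_I$ have no algebraicity, by strong amalgamation. So if $\Aut(\M_I)\cong\Aut(\M_J)$, then the two groups are conjugate, and $I=J$.
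\end{proof}

\begin{thebibliography}{BFKM24}
\bibitem[Aga16]{aga16} L. Agarwal. Reducts of the generic digraph. \emph{Ann. Pure Appl. Logic} 167 (2016), 370--391.
\bibitem[AK18]{ak18} L. Agarwal and M. Kompatscher. $2^{\aleph_0}$ pairwise nonisomorphic maximal-closed subgroups of $\Sym(\mathbb{N})$ via the classification of the reducts of the Henson digraphs. \emph{J. Symb. Log.} 83 (2018), 395--415.
\bibitem[Bod15]{bod15} M. Bodirsky. Ramsey classes: examples and constructions. In \emph{Surveys in Combinatorics 2015}. Cambridge University Press, 2015.
\bibitem[BP11]{bp11} M. Bodirsky and M. Pinsker. Reducts of Ramsey structures. In \emph{Model Theoretic Methods in Finite Combinatorics}, Contemp. Math. 558. AMS, 2011.
\bibitem[BPP15]{bpp15} M. Bodirsky, M. Pinsker and A. Pongr\'acz. The 42 reducts of the random ordered graph. \emph{Proc. Lond. Math. Soc.} 111 (2015), 591--632.
\bibitem[BPT13]{bpt13} M. Bodirsky, M. Pinsker and T. Tsankov. Decidability of definability. \emph{J. Symb. Log.} 78 (2013), 1036--1054.
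\bibitem[Bdr24]{bdr24} B. Bodor. Classification of $\omega$-categorical monadically stable structures. \emph{J. Symb. Log.} 89 (2024). arXiv:2011.08793.
\bibitem[Bdr25]{bdr25} B. Bodor. Structures with not too fast unlabelled growth. arXiv:2507.16985.
\bibitem[BFKM24]{bfkm24} M. Boja\'nczyk, J. Fijalkow, B. Klin and J. Moerman. Orbit-finite-dimensional vector spaces and weighted register automata. \emph{TheoretiCS} 3 (2024).
\bibitem[Hod97]{hod97} W. Hodges. \emph{A Shorter Model Theory}. Cambridge University Press, 1997.
\bibitem[JZ08]{jz08} M. Junker and M. Ziegler. The 116 reducts of $(\mathbb{Q},<,a)$. \emph{J. Symb. Log.} 73 (2008), 861--884.
\bibitem[KPT05]{kpt05} A. S. Kechris, V. G. Pestov and S. Todorcevic. Fra\"iss\'e limits, Ramsey theory, and topological dynamics of automorphism groups. \emph{Geom. Funct. Anal.} 15 (2005), 106--189.
\bibitem[NR83]{nr83} J. Ne\v{s}et\v{r}il and V. R\"odl. Ramsey classes of set systems. \emph{J. Combin. Theory Ser. A} 34 (1983), 183--201.
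\bibitem[PS17a]{ps1} G. Paolini and S. Shelah. The strong small index property for free homogeneous structures. arXiv:1703.10517.
\bibitem[PS17b]{ps2} G. Paolini and S. Shelah. Reconstructing structures with the strong small index property up to bi-definability. arXiv:1703.10498.
\bibitem[Pon17]{pon17} A. Pongr\'acz. Reducts of the Henson graphs with a constant. \emph{Ann. Pure Appl. Logic} 168 (2017).
\bibitem[Sim22]{sim22} P. Simon. NIP $\omega$-categorical structures: the rank 1 case. \emph{Proc. Lond. Math. Soc.} 125 (2022).
\bibitem[Tho91]{tho91} S. Thomas. Reducts of the random graph. \emph{J. Symb. Log.} 56 (1991), 176--181.
\bibitem[Tho96]{tho96} S. Thomas. Reducts of random hypergraphs. \emph{Ann. Pure Appl. Logic} 80 (1996), 165--193.
\bibitem[YBK26]{ybk26} J. Yang, M. Boja\'nczyk and B. Klin. The finite length property of the Rado graph and friends. In \emph{LICS 2026}. arXiv:2605.21681.
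\end{thebibliography}

\end{document}
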